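\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\zz}{\mathfrak z}
\newcommand{\gh}{\mathfrak g}

\title{The critical jump of long-range models in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the size of the jump of the order parameter $\theta$ in one-dimensional models whose interaction is asymptotic to $\beta/r^2$. For Bernoulli percolation, we prove the conjecture of Imbrie and Newman that $\beta\theta^2=1$ at criticality. For FK percolation with any real $q>1$, we prove that the critical value of $\beta\theta^2$ is either $1$ or at least $2q/(q-1)$. This is sharp for every integer $q\ge3$: the critical values are dense in $[2q/(q-1),\infty)$. The identity $\beta\theta^2=1$ also fails for the pure $1/r^2$ Potts chain when $q$ is large.
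\end{abstract}

\maketitle

\section{Setting}

On the line, the decay $1/r^2$ is the borderline for the existence of a phase transition. Dyson \cite{Dys} proved that the Ising model orders for slower power laws. For $1/r^2$, Thouless \cite{Tho} and Anderson, Yuval and Hamann \cite{AYH} predicted that the order parameter $\theta$ jumps. The existence of the transition was proved in \cite{FS} for the Ising model and in \cite{NS} for percolation. The jump was proved in \cite{AN,ACCN}, in the form ``$\theta>0$ implies $\beta\theta^2\ge1$''. Imbrie and Newman \cite{IN} showed that order is possible for every $\beta>1$. Duminil-Copin, Garban and Tassion \cite{DGT} gave short proofs of these last two results.

This leaves open the size of the jump for a given interaction. The ``$M^2\beta=1$'' conjecture of \cite{IN} says that the inequality is an equality at criticality. B\"aumler and Hutchcroft \cite{BH} proved a hierarchical analogue for percolation, and list the conjecture on $\Z$ as open. Bhattacharya \cite{Bha} recently obtained the equality for the Ising model, using the Lee--Yang theorem and correlation inequalities specific to that model. For Potts models, Cardy \cite{Car} predicted a transition of Kosterlitz--Thouless type for all $q$. The simulations of \cite{LM} support a universal jump for $q=3$, while those of \cite{BDD} suggest a first-order transition for large $q$.

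We first prove the conjecture for Bernoulli percolation. We then turn to FK percolation and Potts models, where the answer has two alternatives.

A \emph{kernel} is a sequence $j=(j(n))_{n\ge1}$ of nonnegative numbers such that
\[
\beta=\beta(j):=\lim_{n\to\infty}n^2j(n)\quad\text{exists in }(0,\infty).
\]
The distance between two kernels is $\sup_n n^2|j(n)-j'(n)|$. The \emph{coupling} of the edge $\{x,y\}$ is $j_{xy}=j(|x-y|)$, and $j(U,U')=\sum_{x\in U,y\in U'}j_{xy}$. The model of \cite{DGT} corresponds to the kernel $j_{\beta,\lambda}$ equal to $\lambda$ at $n=1$ and to $\beta/n^2$ for $n\ge2$.

\section{Long-range Bernoulli percolation}

\subsection{Statement of the result.}

Under $\mathbb P=\mathbb P_j$, the edges $\{x,y\}\subset\Z$ are open independently with probabilities $1-e^{-j_{xy}}$. Let $\theta=\theta(j)$ be the probability that the cluster of $0$ is infinite. We use two known results.
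\begin{itemize}
\item[(K1)] If $\theta(j)>0$, then $\beta(j)\theta(j)^2\ge1$ \cite{AN,ACCN}.
\item[(K2)] If $b>1$, then $\theta(j_{b,\lambda})>0$ for $\lambda$ large enough \cite{IN,DGT}.
\end{itemize}

Call a kernel \emph{critical} if it lies on the boundary of the set $\{\theta>0\}$. For example, if $J$ is a kernel and $t_c=\inf\{t:\theta(tJ)>0\}$, then $t_cJ$ is critical. Here $t_c>0$ by (K1), and $t_c<\infty$ by (K2) applied on a sublattice. Likewise, $j_{\beta,\lambda}$ is critical at every point of the critical curve in the $(\beta,\lambda)$ quadrant.

The function $\theta$ is the infimum over $R$ of the probability that $0$ is connected to the outside of $[-R,R]$, so it is upper semicontinuous. By (K1), critical kernels therefore satisfy $\beta\theta^2\ge1$.

\begin{theorem}\label{thm:perco}
Every critical kernel satisfies $\beta\theta^2=1$.
\end{theorem}

\subsection{Notation.}

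Intervals are intervals of integers. A \emph{cluster in $I$} is a connected component of the graph formed by the open edges with both endpoints in $I$. Constants $c,C$ may depend on $j$, and later on $q$. A finite interval $I$ is \emph{$\eps$-good} if there is a cluster $\mathbf C$ in $I$ such that
\begin{equation}\label{eq:good}
|\mathbf C\cap I'|\ge\theta|I'|-\eps|I|\quad\text{for every interval }I'\subset I.
\end{equation}

With Section~\ref{sec:FK} in mind, we isolate the following property, which Bernoulli percolation has with $q=1$. For every set $F$ of edges of total coupling $w$,
\begin{equation}\label{eq:FE}
e^{-w}\le\mathbb P[\text{all edges of $F$ are closed}\mid\text{the other edges}]\le e^{-w/q}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:perco}.}

We show that a kernel with $\beta\theta^2>1$ satisfies a finite-size criterion, and is therefore not critical. The difficulty is to connect the points of the infinite cluster \emph{inside} an interval. The first step is to show that they split into a bounded number of pieces.

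\begin{lemma}\label{lem:few}
Let $B\ge1$. Consider a random graph on a finite interval $I$ in which, given the other edges, each edge $\{x,y\}$ is closed with probability at least $\exp(-B/|x-y|^2)$. Let $D(d)$ be the number of clusters of diameter at least $d$. Then $\mathbb E[D(d)]\le C_B|I|/d$ for every $d>0$, where $C_B$ depends only on $B$.
\end{lemma}

\begin{proof}
Set $f(d)=d\,\mathbb E[D(d)]/|I|$, so that $f(d)\le d$. Let $d\ge200$, $r=\lfloor d/100\rfloor$ and $\eps=1/(4B)$. Call a cluster \emph{thin} if it has diameter at least $d$, at most $\eps d/8$ vertices, and no open edge longer than $r$. The expected number of other clusters of diameter at least $d$ is at most $B|I|/r+8|I|/(\eps d)$.

Say that a set $A$ is \emph{sparse at $a$} if $|A\cap[a-v,a)|\le\eps v$ for all $v\ge1$. There are at most $|A|/\eps$ points at which $A$ is not sparse, as one sees by selecting disjoint violating intervals greedily from right to left. So a thin cluster with leftmost point $x_0$ is sparse at $d/4$ or more points $a\in(x_0+d/2,x_0+d]$.

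For such a point $a$, let $A$ be the cluster of $x_0$ in $I\cap(-\infty,a)$. Then
\begin{equation}\label{eq:pair}
A\text{ is sparse at }a,\qquad u:=a-\max A\in[1,r],\qquad \operatorname{diam}A\ge d/3 .
\end{equation}
Moreover the following event $E(A,a)$ occurs: $A$ is a cluster in $I\cap(-\infty,a)$, and no open edge longer than $r$ touches $A$. The pair $(A,a)$ determines the thin cluster.

Fix a pair satisfying \eqref{eq:pair}. The event $E(A,a)$ does not depend on the edges of length at most $r$ from $A$ to $[a,\infty)$. If it occurs and these edges are closed, then $A$ is a cluster in $I$. By sparseness and summation by parts, the sum of $B/|x-y|^2$ over these edges is at most
\[
\sum_{x\in A\cap[a-r,a)}\frac{2B}{a-x}\le2B\eps\Big(1+\log\frac ru\Big)=\frac12\log\frac{er}u .
\]
Thus $\mathbb P[E(A,a)]\le(er/u)^{1/2}\,\mathbb P[A\text{ is a cluster in }I]$. Summing over $u\le r$ and over $A$ gives
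\[
\tfrac d4\,\mathbb E[\text{number of thin clusters}]\le4r\,\mathbb E[D(d/3)].
\]
Hence $f(d)\le C'_B+\frac12f(d/3)$ for $d\ge200$, and $f$ is bounded in terms of $B$.
\end{proof}

The next proof uses only \eqref{eq:FE} and ergodicity under translations.

\begin{lemma}\label{lem:giant}
If $\theta>0$, then for every $\eps>0$ the probability that $[0,n)$ is $\eps$-good tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Assume $\eps<\theta/10$. Let $I=[0,n)$, let $K$ be a large constant and set $r=\lfloor n/K\rfloor$. Obtain $\omega'$ from the configuration $\omega$ by closing all edges longer than $r$ that touch $I$. These edges have total coupling at most $CK$. By \eqref{eq:FE}, $\mathbb P[\omega'\in E]\le e^{CK}\mathbb P[\omega\in E]$ for every event $E$.

The ergodic theorem therefore transfers from $\omega$ to $\omega'$. If $V$ is the union of the infinite clusters of $\omega'$, then for fixed $K$,
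\begin{equation}\label{eq:erg}
\frac1n\max_{I'\subset I}\Big||V\cap I'|-\theta|I'|\Big|\longrightarrow0\quad\text{in probability},
\end{equation}
where the maximum is over intervals. We work on the event that this quantity is small in terms of $\eps$ and $K$.

Let $I_0=[\eps n,(1-\eps)n)$ and $U=V\cap I_0$. For $K$ large, each point of $U$ lies in a cluster of $\omega'$ in $I$ of diameter at least $\eps n/2$. These clusters partition $U$ into $N$ pieces. By Lemma~\ref{lem:few}, $\mathbb E[N]\le C/\eps$, \emph{uniformly in $K$}.

Consider a splitting $U=U_1\sqcup U_2$ into unions of pieces with $|U_1|,|U_2|\ge\eps n$. For $s=4^ir\le\eps n/2$, cut $I_0$ into intervals of length $s$ and discard the remainder. Call such an interval \emph{$k$-rich} if it contains at least $\eps s/2$ points of $U_k$. By \eqref{eq:erg} each interval is $1$-rich or $2$-rich, and by counting both kinds occur.

Join two of these intervals when their indices differ by $2$ or $3$. The resulting graph is connected, so some $1$-rich interval is joined to a $2$-rich one. Hence the edges from $U_1$ to $U_2$ with length in $(s,4s)$ have total coupling at least $c\eps^2$. Summing over $s$, those longer than $r$ have total coupling at least $c\eps^2\log(\eps K)$.

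By \eqref{eq:FE}, given $\omega'$, the probability that some splitting is crossed by no open edge of $\omega$ is at most $2^N(\eps K)^{-c\eps^2/q}$. If every splitting is crossed, then one cluster of $\omega$ in $I$ contains all but $\eps n$ points of $U$, and $I$ is $4\eps$-good. Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

It remains to coarse-grain. Showing that the percolating parameters form an open set is a classical strategy, see \cite{Ber,BH}. The reduction to (K2) through a diluted chain of blocks is also the last step of \cite{Bha}, although dilution is handled differently there.

\begin{lemma}\label{lem:criterion}
Assume that $\beta\theta^2>1$ and that $\limsup_n\mathbb P_j[[0,n)\text{ is $\eps$-good}]=1$ for every $\eps>0$. Then $\theta(j')>0$ for all $j'$ close enough to $j$.
\end{lemma}

\begin{proof}
Choose $b>1$, $\delta>0$ and $\beta'<\beta$ with $(1+2\delta)b<\beta'\theta^2$. By (K2), choose $\hat\jmath=j_{b,\lambda}$ with $\theta(\hat\jmath)>0$, and put $\tilde\jmath=(1+2\delta)\hat\jmath$. There is $v_0$ such that $j'(v)\ge\beta'/v^2$ for all $v\ge v_0$ and all $j'$ near $j$. Goodness always refers to $\theta=\theta(j)$.

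\emph{Couplings between good blocks.} Let $H_i=[in,(i+1)n)$. In each $\eps$-good block choose a cluster $\mathbf C_i$ as in \eqref{eq:good}. Let $F\ge0$ be a function on $H_i\times H_{i+d}$ that is monotone in each variable. Its level sets in each variable are intervals, so two applications of \eqref{eq:good} give
\[
\sum_{\mathbf C_i\times\mathbf C_{i+d}}F\ \ge\ \theta^2\sum_{H_i\times H_{i+d}}F-2\eps n^2\max F .
\]
For $d\ge2$, take $F=(y-x)^{-2}$. By convexity, $j'(\mathbf C_i,\mathbf C_{i+d})\ge\beta'(\theta^2-8\eps)/d^2$. For $d=1$, take $F=(y-x+\eps^{1/4}n)^{-2}$. The pairs at distance less than $v_0$ are negligible for large $n$, so $j'(\mathbf C_i,\mathbf C_{i+1})\ge c\log(1/\eps)-C$. We may thus fix $\eps$ such that, for all large $n$,
\begin{equation}\label{eq:coarse}
j'(\mathbf C_i,\mathbf C_{i+d})\ge\tilde\jmath(d)\quad\text{for all }d\ge1.
\end{equation}

\emph{Dilution.} On a finite interval, retain each site independently with probability $1-\eta$, and run the model with kernel $\tilde\jmath$ on the retained sites. We claim that for $\eta$ small, independently of the interval, the open edges dominate the undiluted model with kernel $(1+\delta)\hat\jmath$.

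Fix an edge $e$, an endpoint $x$ of $e$, and the states $\xi$ of the other edges. Let $w=2\sum_v\tilde\jmath(v)$. Whatever the status of the other sites, the probability of $\xi$ when $x$ is retained is at least $e^{-w}$ times its probability when $x$ is deleted. Given $\xi$, both endpoints of $e$ are therefore retained with probability at least $1-2\eta e^w/(1-\eta)$. The conditional probability that $e$ is open is at least this factor times $1-e^{-\tilde\jmath_e}$. Since $\hat\jmath$ is bounded, for small $\eta$ this is at least $1-e^{-(1+\delta)\hat\jmath_e}$ for every $e$. Holley's criterion gives the claim.

\emph{Conclusion.} Fix a large $n$ for which $H_0$ is $\eps$-good with $\mathbb P_j$-probability greater than $1-\eta$. The same holds under $\mathbb P_{j'}$ for $j'$ near $j$. By \eqref{eq:coarse} and the claim, the connections between the clusters $\mathbf C_i$ dominate the model with kernel $(1+\delta)\hat\jmath$, which percolates.
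\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perco}]
A critical kernel has $\beta\theta^2\ge1$. If the inequality were strict, Lemmas~\ref{lem:giant} and~\ref{lem:criterion} would place it in the interior of $\{\theta>0\}$.
\end{proof}

\section{Long-range Fortuin--Kasteleyn percolation and Potts models}\label{sec:FK}

\subsection{Statement of the results.}

Let $q\ge1$. On a finite graph with a distinguished \emph{ghost} vertex $\gh$, the FK measure is proportional to $q^{k(\omega)}\mathbb P[\omega]$, where $k(\omega)$ counts the clusters that do not contain $\gh$. The free measure $\phi^0_I$ lives on the edges inside $I$. The wired measure $\phi^1_I$ lives on the edges touching $I$, with $\Z\setminus I$ identified with $\gh$. Let $\phi^0,\phi^1$ be their limits as $I\uparrow\Z$. Let $\theta^0$ and $\theta$ be the probabilities that $0$ is in an infinite cluster under $\phi^0$ and $\phi^1$.

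We use the domain Markov property, the FKG inequality and the usual comparison inequalities, together with the following standard facts \cite{ACCN,Gri,GKN}.
\begin{itemize}
\item The measures $\phi^0$ and $\phi^1$ are ergodic, satisfy \eqref{eq:FE}, and have at most one infinite cluster.
\item $\theta=\inf_R\phi^1_{[-R,R]}[0\leftrightarrow\gh]$.
\item Along a ray $(tJ)_{t>0}$, one has $\phi^0=\phi^1$ for all but countably many $t$. In particular,
\begin{equation}\label{eq:ray}
\theta(tJ)\le\theta^0(t'J)\le\theta(t'J)\quad\text{for }t<t'.
\end{equation}
\end{itemize}
Both (K1) and (K2) hold for every $q\ge1$ \cite{ACCN,IN,DGT}. We define critical kernels and $t_c$ as before, and critical kernels again satisfy $\beta\theta^2\ge1$. Set
\[
\kappa_q=\frac{2q}{q-1}.
\]

\begin{theorem}\label{thm:FK}
\leavevmode
\begin{itemize}
\item[(i)] Let $q>1$ be real. If $\beta\theta^2<\kappa_q$, then $\phi^0=\phi^1$. If in addition $j$ is critical, then $\beta\theta^2=1$.
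\item[(ii)] Let $q\ge3$ be an integer. For all $\kappa>\kappa_q$ and $\eta>0$, there is a kernel $J$ such that $|\beta\theta^2-\kappa|<\eta$ at $t_cJ$.
\item[(iii)] Let $J(n)=1/n^2$. As $q\to\infty$ along the integers, $t_c\to\infty$ and $\theta(t_cJ)\to1$.
\end{itemize}
\end{theorem}

In the model of \cite{DGT}, part (i) gives $\theta=\beta^{-1/2}$ at every critical point with $\beta<\kappa_q$. This covers all $q$ at once when $\beta\le2$. Part (iii) shows that in the same model, with $\lambda=\beta$, the identity is false for large integers $q$.

For integer $q\ge2$, $\theta$ is the spontaneous magnetization of the Potts model. Let $\Sigma_q$ be the set of values taken by $\beta\theta^2$ at $t_cJ$ as $J$ ranges over all kernels. Applying (i) to $J=j_{3/2,\lambda}$ with $\lambda$ large shows that $1\in\Sigma_q$. We obtain the following.

\begin{corollary}
For every integer $q\ge3$, the closure of $\Sigma_q$ is $\{1\}\cup[\kappa_q,\infty)$.
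\end{corollary}

\begin{remark}
Theorem~\ref{thm:perco} gives $\Sigma_1=\{1\}$, and the theorem of \cite{Bha}, which our proofs do not use, gives $\Sigma_2=\{1\}$. Among integers, the jump is thus universal exactly when $q\le2$. For non-integer $q$ we prove the gap, but we do not decide whether values in $[\kappa_q,\infty)$ occur. Nor do we decide which alternative holds for $J(n)=1/n^2$ at a given small $q\ge3$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:FK}(i).}

Lemma~\ref{lem:giant} applies to $\phi^1$, but a finite-size criterion needs good blocks under \emph{free} boundary conditions. We must therefore compare the two.

The guiding heuristic is that a wall between an ordered and a disordered region of size $n$ has energy $(\beta\theta^2/\kappa_q)\log n$ and entropy $\log n$. Balancing these is the argument of Thouless \cite{Tho}; see \cite{SS} for an early rigorous form. We need it with a bounded error, which we obtain by induction on scales.

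Split the edges of a finite graph into three sets $E_-,E_0,E_+$. Edges to the ghost may be deterministic. For configurations $\omega_\pm$ on $E_\pm$, let $\Psi(\omega_-,\omega_+)=\log\mathbb E[q^{k}]$, where only the edges of $E_0$ are random. Writing $0$ for the empty configuration, define
\[
\Phi(\omega_-,\omega_+)=\Psi(\omega_-,\omega_+)-\Psi(\omega_-,0)-\Psi(0,\omega_+)+\Psi(0,0).
\]
We use two properties.
\begin{itemize}
\item[(a)] $\Phi$ is nonnegative and nondecreasing in each argument. Indeed, opening an edge of $E_-$ adds $\log(\frac1q+(1-\frac1q)p)$ to $\Psi$, where $p$ is the FK probability that its endpoints were already connected. This $p$ increases with $\omega_+$. The same holds with $E_-$ and $E_+$ exchanged.
\item[(b)] Deleting from $E_0$ edges of total coupling $w$ changes $\Psi$ by at most $w$. Indeed, they are all closed with probability $e^{-w}$, and opening them cannot increase $k$.
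\end{itemize}

Let $\Lambda$ be an interval of length $n$, and let $\Lambda_-,\Lambda_+$ be the two adjacent intervals of length $n$. The \emph{window edges} of $\Lambda$ are the edges inside $\Lambda_-\cup\Lambda\cup\Lambda_+$ that touch $\Lambda$. For $a,b\in\{0,1\}$, attach all of $\Lambda_-$ to $\gh$ if $a=1$, and all of $\Lambda_+$ if $b=1$. Let $Z^{ab}=\mathbb E[q^k]$ and $\phi^{ab}$ be the resulting partition function and FK measure on the window edges. Set
\[
G(n)=\log\frac{Z^{11}Z^{00}}{Z^{10}Z^{01}} .
\]

\begin{lemma}\label{lem:G}
If $\beta\theta^2<\kappa_q$, then $\liminf_{n\to\infty}G(n)<\infty$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ such that $\alpha:=(1-\frac1q)(\beta+\eps)(\theta+\eps)^2<2$. Fix $R$ such that $\phi^1_{[-R,R]}[0\leftrightarrow\gh]\le\theta+\eps$. We find $M$ and $G_0$ such that
\begin{equation}\label{eq:rec}
G(M\ell)\le\max\{G_0,G(\ell)\}
\end{equation}
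for all large multiples $\ell$ of $3$, which proves the lemma. Below, the constants $C$ do not depend on $M$ or $\ell$. Let $n=M\ell$, cut $\Lambda$ into blocks $T_1,\dots,T_M$ of length $\ell$, and write $\mu=\phi^{11}$ and $\nu=\phi^{00}$.

\emph{Step 1: if $G(n)$ is large, every block distinguishes $\mu$ from $\nu$.}
Fix a block $T$ and a configuration $X$ of the edges inside $T$. Let $Z^{ab}(X)$ be the contribution of $X$ to $Z^{ab}$. Let $N(X)$ be the number of clusters of $X$ meeting both outer thirds of $T$.

Delete the edges of length at least $\ell/3$ that are not inside $T$. Their total coupling is at most $CM$. Every remaining edge not inside $T$ lies entirely to the left or entirely to the right of the middle third of $T$. After the clusters of $X$ are contracted, these two families of edges share at most $N(X)$ vertices besides $\gh$. So, up to an error between $0$ and $N(X)$, the number $k$ is a function of the left edges plus a function of the right edges. It follows that
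\[
Z^{11}(X)Z^{00}(X)\le e^{CM}q^{2N(X)}Z^{10}(X)Z^{01}(X).
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:few}, for every $N_0$,
\[
\sum_X\min\{\mu(X),\nu(X)\}\le\frac C{N_0}+e^{CM}q^{N_0}e^{-G(n)/2}.
\]
Hence there is $G_0=G_0(M)$ with the following property. If $G(n)\ge G_0$, then each block $T$ carries an event $A_T$ with $\mu[A_T]\ge1-M^{-2}$ and $\nu[A_T]\le M^{-2}$. We assume from now on that $G(n)\ge G_0$.

\emph{Step 2: the entropy of the wall.}
Let $i$ be even with $M/3\le i\le2M/3$. Let $E_-$ consist of the edges with both endpoints to the left of $T_i$, together with the ghost edges of the vertices there. Define $E_+$ likewise on the right, and let $E_0$ be the rest. Write $\Phi_i$ for the corresponding function $\Phi$.

Under $\phi^{ab}$, the law of $(\omega_-,\omega_+)$ has the form $\pi^a_-(\omega_-)\pi^b_+(\omega_+)e^{\Phi_i}/Z^{ab}$. Given a law $\rho$ of $(\omega_-,\omega_+)$ with marginals $\rho_\pm$, extend it to $E_0$ using the conditional FK measure. Its relative entropy is
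\begin{equation}\label{eq:H}
H(\rho\,|\,\phi^{ab})=H(\rho_-|\pi_-^a)+H(\rho_+|\pi_+^b)+\mathcal I(\rho)-\rho[\Phi_i]+\log Z^{ab},
\end{equation}
where $\mathcal I(\rho)\ge0$ is the mutual information between $\omega_-$ and $\omega_+$.

We build two laws with a wall at $T_i$. The first is $\rho_i=\mu_-\otimes\nu_+$. It satisfies $\mathcal I(\rho_i)=0$ and $\rho_i[\Phi_i]\ge0$. For the second, $\rho_i'$, sample $(\omega_-,\omega_+)$ from $\nu$. Then increase $\omega_+$ to a sample of $\mu_+$, using a monotone coupling of $\nu_+$ and $\mu_+$ that does not look at $\omega_-$. By the data processing inequality and (a),
\[
\mathcal I(\rho_i')\le\mathcal I(\nu),\qquad\rho_i'[\Phi_i]\ge\nu[\Phi_i].
\]
Add \eqref{eq:H} for $(\rho_i,\phi^{10})$ and $(\rho_i',\phi^{01})$. Subtract it for $(\mu,\phi^{11})$ and $(\nu,\phi^{00})$, where the left-hand side is zero. The terms involving marginals cancel, leaving
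\begin{equation}\label{eq:wall}
H(\rho_i\,|\,\phi^{10})+H(\rho_i'\,|\,\phi^{01})\le\mu[\Phi_i]-G(n).
\end{equation}

Now choose $i$ uniformly among its $m\ge M/7$ possible values. Under $\rho_i$, each block to the left of $T_i$ has its law under $\mu$, and each block to the right has its law under $\nu$. The events $A_T$ on the odd blocks thus determine $i$ with error probability at most $1/M$. By Fano's inequality, the mutual information between $i$ and the configuration is at least $(1-1/M)\log m-\log2\ge\log M-C$.

The average of $H(\rho_i|\phi^{10})$ equals this mutual information plus the relative entropy of the mixture of the $\rho_i$. So it is at least $\log M-C$. The same holds for $\rho_i'$, and \eqref{eq:wall} gives
\begin{equation}\label{eq:entropy}
G(n)\le\max_i\mu[\Phi_i]-2\log M+C.
\end{equation}

\emph{Step 3: the energy of the wall.}
Let $F_-$ and $F_+$ be the parts of $\Lambda$ to the left of $T_{i-1}$ and to the right of $T_{i+1}$. In $E_0$, keep only the window edges of $T_i$ and the edges between $F_-$ and $F_+$. The other edges have total coupling at most $C$, so (b) applies. For large $\ell$,
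\[
w:=j(F_-,F_+)\le(\beta+\eps)\log M+C.
\]

By (a), we may enlarge $\omega_\pm$ by attaching to $\gh$ every cluster that meets $T_{i\pm1}$ or has more than $2R+1$ vertices. Let $S_\pm\subset F_\pm$ be the sets of vertices then connected to $\gh$. In each of the four terms of $\Phi_i$, the two remaining families of edges touch no common cluster other than that of $\gh$. Their contributions to $\Phi_i$ therefore add, and the window edges contribute exactly $G(\ell)$.

For the edges between $F_-$ and $F_+$, we must estimate $\log\mathbb E[q^{-Y}]$, where $Y$ is the amount by which they decrease $k$. Represent them as a Poisson multigraph with intensities $j_{xy}$. Since $Y$ is at most the number of edges, we always have
\[
\log\mathbb E[q^{-Y}]\ge-(1-\tfrac1q)w .
\]
We use this for the terms $(\omega_-,0)$ and $(0,\omega_+)$.

For $(\omega_-,\omega_+)$, the probability that two edges touch the same cluster not containing $\gh$ is at most $CRw/\ell$. Outside this event, $Y$ is the number of edges that do not join $S_-$ to $S_+$. So, as $\ell\to\infty$ with $M$ fixed,
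\[
\log\mathbb E[q^{-Y}]\le-(1-\tfrac1q)\big(w-j(S_-,S_+)\big)+o(1).
\]
The same bound holds for $(0,0)$ with $S_\pm$ empty. Altogether,
\[
\Phi_i\le G(\ell)+(1-\tfrac1q)\,j(S_-,S_+)+C.
\]

Vertices within distance $R$ of an end of $F_\pm$ contribute $o(1)$ to $j(S_-,S_+)$. Any other $x\in S_-$ is connected by $\omega_-$ to the outside of $[x-R,x+R]$. Given $\omega_+$, this has probability at most $\theta+\eps$, and symmetrically on the right. Hence $\mu[\Phi_i]\le G(\ell)+\alpha\log M+C$.

With \eqref{eq:entropy}, we get $G(n)\le G(\ell)-(2-\alpha)\log M+C$. Choosing $M$ large proves \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}(i)]
Let $\ell\to\infty$ along a sequence on which $G(\ell)$ is bounded, and fix $m\ge6$. Cut $I=[0,m\ell)$ into blocks $T_1,\dots,T_m$ and put $I^\circ=T_3\cup\dots\cup T_{m-2}$.

Consider $\phi^0_\Lambda$ or $\phi^1_\Lambda$ for an interval $\Lambda\supset I$. Let $E_+$ be the edges inside $I^\circ$, and $E_-$ the edges that do not touch $T_2\cup\dots\cup T_{m-1}$. In $E_0$, keep only the window edges of $T_2$ and $T_{m-1}$. The others have total coupling at most $Cm$. After this deletion, attaching all vertices on both sides to $\gh$ and using (a) gives $0\le\Phi\le2G(\ell)$.

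So the law of the edges inside $I^\circ$ is within a bounded factor of a law that depends neither on $\Lambda$ nor on the boundary condition. Consequently, for every event $E$ depending on these edges,
\begin{equation}\label{eq:mix}
\phi^0_I[E]\le C_m\phi^1[E]\qquad\text{and}\qquad\phi^0[E]\le C_m\phi^1[E].
\end{equation}
The second bound and translation invariance give $\phi^0\le C_m\phi^1$. Since $\phi^1$ is ergodic, $\phi^0=\phi^1$.

Now suppose that $j$ is critical and $\beta\theta^2>1$. By Lemma~\ref{lem:giant} and the first bound in \eqref{eq:mix}, $I^\circ$ is $\eps$-good with $\phi^0_I$-probability tending to $1$. In that case $I$ is $(\eps+4/m)$-good. So for every $\eps>0$,
\[
\limsup_n\phi^0_{[0,n)}\big[[0,n)\text{ is $\eps$-good}\big]=1.
\]
Under this hypothesis, the proof of Lemma~\ref{lem:criterion} applies to free measures, with three changes.

First, the configurations inside the blocks $H_i$ dominate independent samples of $\phi^0_{H_i}$, and we choose the $\mathbf C_i$ in these samples. Given the edges inside the blocks, the edges between the $\mathbf C_i$ dominate the free FK measure on the graph where each $\mathbf C_i$ is contracted to a point. The couplings of parallel edges add, so \eqref{eq:coarse} applies.

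Second, in the dilution step, $1-e^{-\tilde\jmath_e}$ is replaced by $(e^{\tilde\jmath_e}-1)/(e^{\tilde\jmath_e}-1+q)$ when $\xi$ does not connect the endpoints of $e$. In both cases, replacing $\tilde\jmath$ by $(1+\delta)\hat\jmath$ multiplies this probability by a factor bounded away from $1$, uniformly in $e$. Holley's criterion applies as before.

Third, the free measure with kernel $(1+\delta)\hat\jmath$ percolates, by \eqref{eq:ray}.

Thus $\theta(j')>0$ for all $j'$ near $j$, which contradicts criticality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:FK}(ii) and (iii).}

We show that a first-order mechanism, coming from mean-field theory in (ii) and from large $q$ in (iii), survives at all scales. Such transitions were obtained from reflection positivity in \cite{KS} for large $q$ in dimension at least two, and in \cite{BCC} for interactions that, on the line, decay more slowly than $1/r^2$. For $1/r^2$ we combine reflection positivity with a recursion modelled on that of \cite{DGT}.

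From now on $q$ is an integer, and $j$ is a positive mixture of the exponentials $v\mapsto e^{-\gamma v}$. Then the matrix $(j(x+y-1))_{x,y\ge1}$ is positive semidefinite. Let $\mathsf P$ be the free Potts state, obtained by colouring the clusters of $\phi^0$ uniformly and independently. Represent the colour of $x$ by a standard basis vector $S_x\in\{e_1,\dots,e_q\}\subset\R^q$. The averages of $S$ over $[1,n]$ converge almost surely to
\begin{equation}\label{eq:Sbar}
\bar S=(1-\theta^0)\bar e+\theta^0e_c,\qquad\bar e=(\tfrac1q,\dots,\tfrac1q),
\end{equation}
where $c$ is the colour of the infinite cluster, if there is one. Put
\[
\mathcal E(h,h')=\sum_{x<y}j_{xy}(h_x-h_y)\cdot(h'_x-h'_y),\qquad
\Gamma_h=e^{\mathcal E(h,S)-\frac12\mathcal E(h,h)} .
\]

For an event $E$ on an interval, let $E^{(k)}$ be the event that $E$ and its mirror image $\tilde E$ occur alternately on $k$ consecutive copies of that interval. Set
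\[
\zz(E)=\limsup_k\mathsf P[E^{(k)}]^{1/k}.
\]
The next lemma combines the chessboard estimate and Gaussian domination of \cite{FILS}. We prove the form we need by the multiple reflection argument of \cite{GJ}.

\begin{lemma}\label{lem:RP}
Let $E_1,\dots,E_m$ be events on disjoint intervals. Let $h:\Z\to\R^q$ be finitely supported and constant on each of these intervals. Then
\[
\mathsf P\Big[\Gamma_h\prod_i\mathbf 1_{E_i}\Big]\le\prod_i\zz(E_i).
\]
\end{lemma}

\begin{proof}
Let $\vartheta$ be the reflection $x\mapsto1-x$. Consider symbols $[F,h]$, where $F$ is a local function and $h$ a finitely supported field, both on $[1,\infty)$. On their linear span, define
\[
\langle[F',h'],[F,h]\rangle=\mathsf P[(\vartheta F')\,F\,\Gamma_{\vartheta h'+h}].
\]
This form is positive semidefinite. Indeed, in the box $[1-N,N]$, the Potts weight times $\Gamma_h$ is proportional to $e^{-\frac12\mathcal E(g,g)}$ with $g=S-h$. This is a product of one factor for each half and of the positive semidefinite kernel $\exp\sum_{x,y\ge1}j(x+y-1)\,g_{1-x}\cdot g_y$. Let $N\to\infty$.

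For an event $E$ on $[1,\ell]$ and $p\in\R^q$, let
\[
T[F,h]=[\mathbf 1_E\,\tau_\ell F,\ p\mathbf 1_{[1,\ell]}+\tau_\ell h],
\]
where $\tau_\ell$ is the shift. The adjoint $T^*$ is the same operator with $\tilde E$ in place of $E$. For $n$ a power of $2$, repeated use of the Cauchy--Schwarz inequality gives
\[
\|T\psi\|^2\le\|\psi\|^{2-2/n}\langle\psi,(T^*T)^n\psi\rangle^{1/n}.
\]
The fields appearing in the last bracket are constant on an interval of length $2n\ell$, with fixed pieces at its two ends. They satisfy $\log\Gamma_h=O(\log n)$, so the bracket is at most $n^{O(1)}\mathsf P[E^{(2n-1)}]$. Hence $\|T\psi\|\le\zz(E)\|\psi\|$.

Finally, regard every site outside the given intervals as an interval of length one carrying the trivial event. After a translation, the quantity to be bounded is $\langle[1,0],T_1T_2\cdots T_{m'}[1,0]\rangle$ for operators of the above form.
\end{proof}

Taking $h=0$ shows that $\mathsf P[E]\le\zz(E)$ and that $\zz$ is subadditive. It also shows that $\zz$ does not increase when an event is regarded on a larger interval, and that $\zz$ is submultiplicative over disjoint subintervals.

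Let $\mathcal M$ be a finite subset of the unit ball of $\R^q$, with distinct points at squared distance at least $s\le1$. An interval has \emph{type} $p\in\mathcal M$ with precision $\eps$ if the average of $S$ over it is within $\eps$ of $p$. Two adjacent intervals of length $\ell$ form a \emph{defect} if they have no common type. Let $u(\ell,\eps)$ be the value of $\zz$ on this event. We consider scales $\ell$ such that
\begin{equation}\label{eq:scale}
j(v)\ge\frac\beta{(v+\ell)^2}\ \ (v\ge1),\qquad
j(v)\le\frac{2\beta}{v^2}\ \ (v\ge\ell),\qquad
\sum_{v\le\ell}v^2j(v)\le2\beta\ell .
\end{equation}
If these conditions hold for $\ell$, they hold for all larger scales.

\begin{lemma}\label{lem:types}
There is an absolute constant $A$ such that the following holds. Let $\eps<\sqrt s/4$, and let $d_0\ge2$ and $L\ge8d_0/\eps$ be integers. Assume that
\begin{equation}\label{eq:cond}
2|\mathcal M|^2e^{A\beta}\sum_{d\ge d_0}d^{-\beta(s/2-A\eps)}\le\tfrac1{100}.
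\end{equation}
Let $\ell$ satisfy \eqref{eq:scale} and $u(\ell,\eps)\le1/(50L^2)$. Then, with probability at least $1-2Lu(\ell,\eps)>0$, the average of $S$ over $[1,\ell]$ and $\bar S$ are within $2\eps$ of the same point of $\mathcal M$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. Consider any scale $\ell$ satisfying \eqref{eq:scale} and any precision $\eps<\sqrt s/2$, and write $u=u(\ell,\eps)$.

\emph{The cost of a wall.} Take blocks of length $\ell$ indexed by $-d,\dots,d$, with $d\ge2$, and take $p\ne p'$ in $\mathcal M$. Let $\mathcal K$ be the event that the negative blocks have type $p$, the positive blocks have type $p'$, and the blocks $-1$ and $0$ form a defect. We claim that
\begin{equation}\label{eq:kink}
\zz(\mathcal K)\le u\,e^{C\beta}d^{-\beta(s/2-C\eps)}.
\end{equation}

Let $\varphi$ equal $0$ on the blocks $\le0$ and $1$ on the blocks $\ge2$. On block $1$, let it increase with second differences at most $C/\ell^2$. Extend $\varphi$ by reflections to the $2n$ copies that appear in $\mathcal K^{(2n)}$, and by $0$ outside them. Call the $2n$ copies of block $1$ the \emph{transitions}. They are at least $d$ blocks apart. With $h=(p'-p)\varphi$ and $g=S-p-h$,
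\[
\log\Gamma_h=\tfrac12\mathcal E(h,h)+\sum_x\Delta\varphi(x)\,(p'-p)\cdot g_x,
\qquad\Delta\varphi(x):=\sum_yj_{xy}(\varphi_x-\varphi_y).
\]
Keeping only the pairs that straddle a transition within one copy, we get from \eqref{eq:scale} that
\[
\tfrac12\mathcal E(h,h)\ge2n\beta(\tfrac s2\log d-C).
\]

Let $x$ lie in a block at index distance $k\le d+1$ from the nearest transition. By \eqref{eq:scale}, $|\Delta\varphi(x)|\le C\beta/((k+1)\ell)$. For $k\ge3$ we also have
\[
|\Delta\varphi(x+1)-\Delta\varphi(x)|\le\sum_yj_{xy}|\varphi_{y+1}-\varphi_y|\le\frac{C\beta}{(k\ell)^2}.
\]
On $\mathcal K^{(2n)}$, the average of $g$ over a block with $k\ge3$ has norm at most $\eps$. Such a block therefore contributes at most $C\beta(\eps/k+1/k^2)$ in absolute value to the sum over $x$. A block with $k\le2$ contributes at most $C\beta$. The sites outside the $2n$ copies contribute $O(\log n)$ in total. Hence, on $\mathcal K^{(2n)}$,
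\[
\log\Gamma_h\ge2n\beta\big((\tfrac s2-C\eps)\log d-C\big)-O(\log n).
\]
The field $h$ is constant on each of the $2n$ copies of the defect. So Lemma~\ref{lem:RP} gives $\mathsf P[\Gamma_h\mathbf 1_{\mathcal K^{(2n)}}]\le u^{2n}$, and \eqref{eq:kink} follows.

\emph{The recursion.} Consider $2L'$ consecutive blocks. The event that they contain two disjoint defects has $\zz\le2L'^2u^2$. Suppose that this does not happen, and let $(i,i+1)$ be the first defect, if there is one. The only other possible defect is $(i+1,i+2)$. Set $d=\min(i,2L'-i-1)$.

There are two cases. If $d\ge d_0$ and the types on the two sides of block $i+1$ differ, then an event $\mathcal K$ occurs around that block. Otherwise, all but at most $d_0+1$ blocks share a type, and both halves of the union have that type with precision $\eps+4d_0/L'$.

Each $d$ arises from at most two values of $i$. Choose $A=2C$ with $C$ from \eqref{eq:kink}. By \eqref{eq:cond}, for all precisions up to twice the one in the statement,
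\[
u(L'\ell,\eps+4d_0/L')\le\tfrac1{100}u+2L'^2u^2 .
\]

\emph{Iteration.} Start from the values $\ell_1=\ell$ and $\eps_1=\eps$ of the statement. Set $L_k=k^2L$, $\ell_{k+1}=L_k\ell_k$ and $\eps_{k+1}=\eps_k+4d_0/L_k\le2\eps$. The numbers $v_k=L_k^2u(\ell_k,\eps_k)$ satisfy $v_{k+1}\le16(v_k/100+2v_k^2)$. Since $v_1\le1/50$, they are nonincreasing.

The probability that, for some $k$, two consecutive $\ell_k$-blocks of $[1,\ell_{k+1}]$ form a defect is at most $\sum_kv_k/L_k\le2Lu(\ell,\eps)$. Outside this event, all the intervals $[1,\ell_k]$ have the same type with precision $2\eps$.
\end{proof}

Two observations serve for both (ii) and (iii). First, the total coupling between an interval $\Lambda$ and its complement is $O(\log|\Lambda|)$. So in the definition of $\zz$ we may replace $\mathsf P[E^{(k)}]$ by $Z_\Lambda(E^{(k)})/Z_\Lambda$. Here $\Lambda$ is the union of the $k$ copies, and
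\[
Z_\Lambda=\sum_S\exp\sum_{x<y\in\Lambda}j_{xy}S_x\cdot S_y .
\]

Second, let $K\subset(0,1]$ be closed. Call $t$ \emph{low} if $\beta(tJ)\theta^0(tJ)^2<1$, and \emph{high} if $\theta^0(tJ)\in K$. Suppose that every $t\in[t_-,t_+]$ is low or high, that $t_-$ is low, and that some $t<t_+$ is high. Then
\begin{equation}\label{eq:jump}
t_c\in[t_-,t_+)\quad\text{and}\quad\theta(t_cJ)\in K .
\end{equation}
Indeed, by \eqref{eq:ray} and (K1), a low $t$ satisfies $t\le t_c$, and a high $t$ satisfies $t\ge t_c$. So all of $(t_c,t_+]$ is high. Moreover $\theta(t_cJ)=\lim_{t\downarrow t_c}\theta^0(tJ)$, by \eqref{eq:ray} and upper semicontinuity.

\begin{proof}[Proof of Theorem~\ref{thm:FK}(ii)]
For probability vectors $p\in\R^q$, let $f_t(p)=\frac t2|p|^2-\sum_cp_c\log p_c$. Put
\[
t_q=\frac{2(q-1)}{q-2}\log(q-1),\qquad\theta_q=\frac{q-2}{q-1}.
\]
By \cite{EW}, the maximizers of $f_{t_q}$ are exactly $\bar e$ and the $q$ vectors $(1-\theta_q)\bar e+\theta_qe_c$. Let $\mathcal M$ be this set, for which $s=\theta_q^2(1-1/q)$. For $t<t_q$ the only maximizer is $\bar e$. For $t>t_q$ every maximizer has norm at least $|(1-\theta_q)\bar e+\theta_qe_1|$. Define
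\[
J(v)=\frac\gamma2e^{-\gamma v}+\frac b{(v+1/\gamma)^2},\qquad b=\frac\kappa{t_q\theta_q^2},
\]
and let $j=tJ$, so that $\beta=tb$. At $t=t_q$ we have $\beta s/2=\kappa/\kappa_q>1$.

Choose $\eps$ small and then $\delta$ small. For $|t-t_q|\le\delta$, condition \eqref{eq:cond} then holds with $d_0$ and $L$ independent of $t$ and $\gamma$. By compactness we may also assume that $f_t\le\max f_t-c$ at distance greater than $\eps$ from $\mathcal M$, for some $c>0$.

Let $m=\lceil\gamma^{-1/2}\rceil$, and let $E$ be the event that an interval of length $m$ has no type. Suppose that $\Lambda$ consists of $k$ such intervals, with averages $p^1,\dots,p^k$. Bound $j$ by its maximum on each pair of intervals, and use $2p^i\cdot p^{i'}\le|p^i|^2+|p^{i'}|^2$. As $\gamma\to0$, this gives
\[
\sum_{x<y\in\Lambda}j_{xy}S_x\cdot S_y\le\frac{t+o(1)}2\,m\sum_i|p^i|^2 .
\]
Counting the configurations with given averages, we obtain
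\[
Z_\Lambda(E^{(k)})\le\big[(m+1)^qe^{m(\max f_t-c+o(1))}\big]^k .
\]
Jensen's inequality with a product measure gives $\liminf_k\frac1{km}\log Z_\Lambda\ge\max f_t-o(1)$. So $\zz(E)\le e^{-cm/2}$ for small $\gamma$. The same bound holds for intervals of length $2m$.

No midpoint of two distinct points of $\mathcal M$ belongs to $\mathcal M$. For small $\eps$, the union of two adjacent intervals of different types therefore has no type. Thus $u(m,\eps)\le3e^{-cm/2}$. For small $\gamma$, the scale $\ell=m\lceil\gamma^{-3}\rceil$ satisfies \eqref{eq:scale}. By subadditivity, $u(\ell,\eps)\le2\lceil\gamma^{-3}\rceil u(m,\eps)$, which tends to $0$ with $\gamma$.

Lemma~\ref{lem:types} and \eqref{eq:Sbar} now show that, for small $\gamma$ and all $|t-t_q|\le\delta$,
\[
\theta^0(tJ)\le3\eps\qquad\text{or}\qquad|\theta^0(tJ)-\theta_q|\le3\eps .
\]
For small $\eps$ the first case is low. At $t=t_q-\delta$ the same argument works with $\mathcal M=\{\bar e\}$, so the first case holds. At $t=t_q+\delta/2$ it works with $\mathcal M\setminus\{\bar e\}$, so the second case holds.

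By \eqref{eq:jump}, $|t_c-t_q|\le\delta$ and $|\theta(t_cJ)-\theta_q|\le3\eps$. Since $t_qb\theta_q^2=\kappa$, taking $\eps$ and $\delta$ small proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}(iii)]
Let $j(v)=\beta/v^2$ and $\zeta=\pi^2/6$, and assume that $\frac12\log q\le\beta\zeta\le3\log q$. Every $\ell$ satisfies \eqref{eq:scale}. Take $\mathcal M=\{0,e_1,\dots,e_q\}$ and $s=1$, and fix a small $\eps$. Since $q\le e^{2\zeta\beta}$, condition \eqref{eq:cond} holds for all large $q$, with $d_0$ and $L$ independent of $q$. In this proof, $C$ depends only on $\eps$.

Let $\ell=\lceil\eps^{-2}\rceil$ and $m=2\ell$. Let $E$ be the event that the spins on an interval of length $m$ are neither all equal nor all distinct. Then $u(\ell,\eps)\le\zz(E)$.

To bound $\zz(E)$, set $R=16m$ and $F=\max(\log q,\beta\zeta)$. Note that $\log Z_\Lambda\ge F|\Lambda|-o(|\Lambda|)$. For $x\in\Lambda$, let $r(x)$ be the distance to the previous site of $\Lambda$ with the same spin if this distance is at most $R$, and let $r(x)=\infty$ otherwise. Given the sequence $r$, there are at most $q^{\#\{r=\infty\}}$ configurations.

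Assign to $x$ its interaction with the sites on its left, plus $\log q$ if $r(x)=\infty$. This amount is always at most $F+\beta/R$. Call $x$ \emph{costly} if it is at most $F+\beta/R-\beta/4$. This is the case if $2\le r(x)\le R$, or if $r(x)=1$ and $r(x-1)\ne1$.

On $E^{(k)}$, any two consecutive intervals contain a costly site, because the first contains a site with $r\ne1$ and the second a site with $r\le m$. Summing over the sequences $r$ gives
\[
\zz(E)\le(R+1)^me^{\beta m/R-\beta/8}\le Ce^{-\beta/16}.
\]

Lemma~\ref{lem:types} therefore applies for large $q$. By \eqref{eq:Sbar}, $|\bar S|$ is deterministic, and there are two cases. If $|\bar S|\ge1-2\eps$, then $\theta^0\ge1-3\eps$, and we call $\beta$ high. Otherwise $|\bar S|\le2\eps$. Then, with probability at least $1-Ce^{-\beta/16}$, the interval $[1,\ell]$ has type $0$ and $E$ fails on $[1,m]$, so that $S_1\ne S_2$. By the FKG inequality and uniqueness of the infinite cluster,
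\[
(\theta^0)^2\le\mathsf P[S_1=S_2]\le Ce^{-\beta/16}<1/\beta ,
\]
so $\beta$ is low.

When $\beta\zeta=\frac12\log q$, every site with $r\le R$ is costly. The argument then works with $E$ the event that the spins are not all distinct and with $\mathcal M=\{0\}$, so $\beta$ is low. When $\beta\zeta=2\log q$, every site with $r\ne1$ is costly. It then works with $E$ the event that the spins are not all equal and with $\mathcal M=\{e_1,\dots,e_q\}$, so $\beta$ is high.

By \eqref{eq:jump}, $t_c\ge(\log q)/(2\zeta)$ and $\theta(t_cJ)\ge1-3\eps$ for all large $q$.
\end{proof}

\end{document}
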